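\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bka}[1]{\langle #1\rangle}
\renewcommand{\div}{\mathop{\rm div}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\begin{document}

\title{Forward Self-Similar Solutions of the Defocusing\\
Schr\"odinger Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. We construct classical forward self-similar solutions of the
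defocusing nonlinear Schr\"odinger equation for homogeneous initial data of
any size and without symmetry. In dimensions $n\ge4$ the result covers every
power above the Strauss exponent, including all energy-supercritical powers.
It covers the cubic equation in every dimension $n\ge3$.

\section{Introduction}

Let $n\ge2$ and $p>1$. We study the defocusing nonlinear Schr\"odinger
equation for $u:\R^n\times(0,\infty)\to\mathbb C$,
\begin{equation}\label{NLS}
i\pd_tu+\Delta u=|u|^{p-1}u,\qquad u|_{t=0}=a .
\end{equation}
Put
\[
\si=\frac2{p-1},\qquad s=\frac n2-\si .
\]
The equation is invariant under $u(x,t)\mapsto\la^\si u(\la x,\la^2t)$,
$\la>0$. A solution fixed by all these maps is called {\bf self-similar}. It
has the form
\begin{equation}\label{SS}
u(x,t)=\frac1{(2t)^{\si/2}}\,U\Big(\frac x{\sqrt{2t}}\Big),
\end{equation}
and its initial value is homogeneous:
\begin{equation}\label{data}
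a(x)=|x|^{-\si}g(x/|x|),\qquad g:\Sp\to\mathbb C .
\end{equation}
Three exponents are relevant. The Strauss exponent $p_S$ is the positive root
of $np^2-(n+2)p-2=0$. The mass-critical exponent $1+\frac4n$ corresponds to
$s=0$. The energy-critical exponent $p_E=\frac{n+2}{n-2}$ corresponds to $s=1$,
with $p_E=\infty$ if $n=2$. We have $p_S<1+\frac4n<p_E$.

For $p_S<p<p_E$, Cazenave and Weissler \cite{CW1} solved \eqref{NLS} by
contraction in the class
\begin{equation}\label{CW}
\sup_{t>0}t^\beta\|u(t)\|_{L^{p+1}}<\infty,\qquad
\beta=\frac\si2-\frac n{2(p+1)},
\end{equation}
and obtained self-similar solutions for small data of the form \eqref{data}.
Other powers and classes of data were treated in \cite{CW2,RY,Pl,Fu}. All these
results need $g$ to be small, and they derive self-similarity from uniqueness.
Large radial profiles can be studied by ODE methods; see Kavian and Weissler
\cite{KW} for $p=1+\frac4n$. For large non-radial $g$ we know of no existence
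theorem. The large-data theory in Sobolev spaces does not apply, since a
nonzero $a$ lies in none of them. Moreover, for $p>p_E$ even smooth localized
data can blow up \cite{MRRS}.

For the Navier-Stokes equations the corresponding question was answered by Jia
and \v Sver\'ak \cite{JS} in $\R^3$ and by Korobkov and Tsai \cite{KT} in the
half space. See \cite{AGKR,GLX,LZZ} for other dimensions. The proof in
\cite{JS} depends on parabolic smoothing, which \eqref{NLS} lacks. The proof in
\cite{KT} uses only the elliptic equation for the profile, and we carry this
approach over to \eqref{NLS}. Set
\[
p_*=\max\Big\{3,\ \frac{11}4+\frac3{2n}\Big\}.
\]

\begin{theorem}\label{main}
Let $a$ be given by \eqref{data}, and assume one of the following:
\begin{itemize}
\item[\rm(a)] $p_S<p<\min\{3,p_E\}$ and $g\in C^2(\Sp)$;
\item[\rm(b)] $1+\frac4n<p<p_*$ and $g\in L^2(\Sp)$;
\item[\rm(c)] $n\ge3$, $p>p_E$ and $g\in H^1(\Sp)\cap L^{p+1}(\Sp)$.
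\end{itemize}
Then there is $U\in C^2(\R^n)$ such that \eqref{SS} is a classical solution of
\eqref{NLS} for $t>0$, $u\in L^p_\loc(\R^n\times[0,\infty))$, and $u(t)\to a$
in $\mathcal D'(\R^n)$ as $t\to0_+$. If $p$ is an odd integer, then
$U\in C^\infty(\R^n)$.

In case {\rm(a)}, $U\in L^{p+1}(\R^n)$. In case {\rm(b)}, $u(t)\to a$ in
$L^2_\loc(\R^n)$, and
\begin{equation}\label{Morrey}
\int_{|x|<r}|u(x,t)|^2dx\le C(n,p)\big(1+\|g\|_{L^2}^2\big)r^{2s},
\qquad \forall r,t>0 .
\end{equation}
In case {\rm(c)}, $u(t)\to a$ in $H^1_\loc(\R^n)\cap L^{p+1}_\loc(\R^n)$.
\end{theorem}

{\it Comments on Theorem \ref{main}}
\begin{enumerate}
\item Neither smallness nor symmetry is assumed for $g$.

\item For $n\ge4$ the three ranges together cover all $p>p_S$. In these
dimensions the range (a) is the whole range of \cite{CW1}. The solution in (a)
belongs to the class \eqref{CW} and satisfies the integral equation; see the
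Remark in Section \ref{S6}.

\item The cubic equation falls under (b) for $n=3,4$ and under (c) for
$n\ge5$. Its self-similar solutions are smooth for all $t>0$, however
supercritical the dimension is.

\item In low dimensions some powers remain open: $\frac{13}4\le p\le5$ for
$n=3$, and $p=3$ or $p\ge\frac72$ for $n=2$. We do not treat $p\le p_S$, and we
make no claim of uniqueness.
\end{enumerate}

\medskip

The idea of the proof is as follows. The function \eqref{SS} solves
\eqref{NLS} for $t>0$ exactly when
\begin{equation}\label{prof}
\cL U:=\Delta U-i(y\cdot\nb U+\si U)=|U|^{p-1}U\qquad\text{in }\R^n,
\end{equation}
and the initial condition becomes a condition on $U$ at infinity. Following
\cite{KT}, we solve \eqref{prof} on Leray's invading domains \cite{Leray} by the
Leray-Schauder theorem, prove bounds that do not depend on the domain, and pass
to the limit. Local compactness is easy here. The difficulty is to keep the data
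from being lost in the limit. Besides the incoming wave $|y|^{-\si}$, the
operator $\cL$ admits the outgoing wave $e^{i|y|^2/2}|y|^{\si-n}$, and the
nonlinearity couples the two far from the origin. We have to show that this
coupling is weak.

In \cite{KT} the uniform bound comes from a contradiction argument, which ends
with a property of the pressure in the limiting Euler system. Our estimates are
direct. In each of the three cases we choose a boundary condition adapted to one
conservation law: the pseudo-conformal law \cite{GV} in (a), mass in (b), and
energy in (c). In case (b) with $p\ge3$ this is not enough, and the missing
estimate again comes from an Euler pressure. At lengths much larger than the
wavelength the profile satisfies a steady compressible Euler system, whose
pressure cannot concentrate by a theorem of Serre \cite{Serre}.

Section \ref{S2} collects identities and local estimates. The a priori bounds
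are proved in Section \ref{S3}, and the problems in balls are solved in Section
\ref{S4}. Section \ref{S5} shows that the boundary data are transmitted to the
interior. Theorem \ref{main} is proved in Section \ref{S6}.

\section{Some properties of solutions to the profile equation}\label{S2}

We write $B_r=\{|y|<r\}$, $S_r=\pd B_r$, $A_r=B_{2r}\setminus B_r$ and
$\bka y=(1+|y|^2)^{1/2}$. The radial derivative is $\pd_r$ and the gradient
tangential to $S_r$ is $\nb_T$. We also put
\[
N(z)=|z|^{p-1}z,\qquad F(z)=\frac{|z|^{p+1}}{p+1},\qquad
D_\kappa Z=y\cdot\nb Z+\kappa Z .
\]
With $\si'=n-\si$, direct computation gives
\begin{align}
\cL\big(e^{i|y|^2/4}Q\big)&=e^{i|y|^2/4}\big(\Delta Q+(\tfrac14|y|^2+is)Q\big),
\label{gaugeQ}\\
\cL\big(e^{i|y|^2/2}Z\big)&=e^{i|y|^2/2}\big(\Delta Z+iD_{\si'}Z\big).
\label{gaugeZ}
\end{align}

\begin{lemma}\label{ident}
{\rm(i)} Let $U\in H^2(B_R)\cap C^1(\bar B_R)$ solve $\cL U=WU$ with $W$ real
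and bounded. Put $\rho=|U|^2$ and $M(r)=\int_{B_r}\rho$. Then
\begin{gather}
\Im\int_{S_r}\bar U\pd_rU=\frac r2M'(r)-sM(r),\qquad 0<r\le R,\label{imag}\\
\tfrac12\Delta\rho+\Im(\bar U\,y\cdot\nb U)=|\nb U|^2+W\rho .\label{real}
\end{gather}
{\rm(ii)} For $Z\in C^2(\bar B_r)$ and real $\kappa,\la$,
\begin{equation}\label{Poh}
\begin{split}
\Re\int_{B_r}\big(\Delta Z-\la N(Z)\big)\overline{D_\kappa Z}
&=\Big(\frac n2-1-\kappa\Big)\int_{B_r}|\nb Z|^2
+\la\big(n-\kappa(p+1)\big)\int_{B_r}F(Z)\\
&\quad+\int_{S_r}\Big(\frac{|D_\kappa Z|^2-\kappa^2|Z|^2}{2r}
-\frac r2|\nb_TZ|^2-\la rF(Z)\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Multiply the equation by $\bar U$. The real part is \eqref{real}. The imaginary
part is $\div\Im(\bar U\nb U)=\frac12\div(y\rho)-s\rho$, which gives
\eqref{imag}. Part (ii) is the Pohozaev identity. It follows from the divergence
theorem and
\begin{align*}
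\Re(\Delta Z\,\overline{D_\kappa Z})
&=\div\big(\Re(\nb Z\,\overline{D_\kappa Z})-\tfrac12y|\nb Z|^2\big)
+(\tfrac n2-1-\kappa)|\nb Z|^2,\\
\Re(N(Z)\overline{D_\kappa Z})&=\div(yF(Z))+(\kappa(p+1)-n)F(Z). \qedhere
\end{align*}
\end{proof}

In the rest of this section $U$ is a $C^2$ solution of
\begin{equation}\label{profc}
\cL U=c(y)N(U)
\end{equation}
with a smooth coefficient $c>0$. We put $Q=e^{-i|y|^2/4}U$ and $\rho=|U|^2$. By
\eqref{gaugeQ} and the inequality $|Q|\Delta|Q|\ge\Re(\bar Q\Delta Q)$,
\begin{equation}\label{Kato}
\Delta|U|\ge\big(c|U|^{p-1}-\tfrac14|y|^2\big)|U|\qquad\text{where }U\ne0 .
\end{equation}
The second part of the next lemma is the barrier argument of Keller and Osserman
\cite{Keller,Osserman}.

\begin{lemma}\label{point}
Suppose that \eqref{profc} holds in $\overline{B(y_0,d)}$, where
$d=(1+|y_0|)^{-1}$. Then
\begin{equation}\label{mean}
|U(y_0)|^2\le C(n)\,d^{-n}\int_{B(y_0,d)}|U|^2 .
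\end{equation}
If $c\ge\frac12$ in this ball, then also
\begin{equation}\label{KO}
|U(y_0)|\le C(n,p)(1+|y_0|)^\si .
\end{equation}
\end{lemma}

\begin{proof}
In the ball we have $|y|\le d^{-1}$, so
$\Delta\rho\ge2\Re(\bar Q\Delta Q)\ge-\frac12d^{-2}\rho$. The local maximum
principle for subsolutions \cite[Theorem 9.20]{GT} gives \eqref{mean}.

Let $q=d\,(d^2-|y-y_0|^2)^{-1}$ and $\Psi=Kq^\si$. Then
$\Psi^{p-1}=K^{p-1}q^2$, $|y|\le q$, and $\Delta\Psi\le C(n,p)q^2\Psi$. For large
$K=K(n,p)$ it follows that
\[
\Delta\Psi\le(c\Psi^{p-1}-\tfrac14|y|^2)\Psi .
\]
The quotient $|U|/\Psi$ tends to zero at the boundary of the ball. At a positive
maximum of it, $\Delta|U|/|U|\le\Delta\Psi/\Psi$, and \eqref{Kato} gives
$|U|\le\Psi$ at that point. Hence $|U|\le\Psi$ everywhere, and
$\Psi(y_0)=Kd^{-\si}$.
\end{proof}

The next lemma is the momentum equation in Madelung's hydrodynamic form. It is a
steady compressible Euler system with pressure $P$ and a third order dispersive
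term.

\begin{lemma}\label{Euler}
Let $P=\frac{p-1}{p+1}\,c|U|^{p+1}$ and
$T=2\Re(\nb Q\otimes\nb\bar Q)+PI$. Then $T$ is symmetric, $T\ge PI$, and in the
sense of distributions
\begin{equation}\label{mom}
\div T=\tfrac12\nb\Delta\rho+\mathbf f,\qquad
\mathbf f=\tfrac12\rho\,y-2s\Im(\bar Q\nb Q)-2F(U)\nb c .
\end{equation}
\end{lemma}

\begin{proof}
Multiply $\Delta Q+(\frac14|y|^2+is)Q=cN(Q)$ by $2\nb\bar Q$ and take real
parts:
\[
\div\big(2\Re\nb Q\otimes\nb\bar Q\big)
+\nb\big(\tfrac14|y|^2\rho-|\nb Q|^2-2cF(U)\big)=\mathbf f .
\]
Multiplying the same equation by $\bar Q$ gives
$\frac14|y|^2\rho-|\nb Q|^2=c|U|^{p+1}-\frac12\Delta\rho$. Substituting this
proves \eqref{mom}.
\end{proof}

We shall apply to $T$ the following case of compensated integrability.

\begin{theorem}[Serre \cite{Serre}]\label{SerreT}
Let $n\ge2$, and let $\mathsf A$ be a smooth compactly supported field of
symmetric positive semidefinite $n\times n$ matrices on $\R^n$. Then
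\[
\int_{\R^n}(\det\mathsf A)^{\frac1{n-1}}\le
C(n)\,\|\div\mathsf A\|_{L^1}^{\frac n{n-1}} .
\]
\end{theorem}

\section{A priori bounds for the profile equation}\label{S3}

In Sections \ref{S3}--\ref{S5} the function $g$ is smooth, $R\ge R_0(n,p)$ is
large, and solutions belong to $C^2(\bar B_R)$. Constants implicit in $\lec$
depend only on $n$, $p$ and an upper bound for the norm of $g$ named in the
relevant case of Theorem \ref{main}. They never depend on $R$. Fix a smooth
nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on
$[2,\infty)$.

In each case we consider \eqref{profc} in $B_R$, with the following coefficient
and boundary condition on $S_R$:
\begin{align}
&c=1, && D_{\si'}\big(e^{-i|y|^2/2}(U-a)\big)=0;\tag{$P_a$}\label{Pa}\\
&c=\exp\Big(-\frac{|y|^2}{R^2-|y|^2}\Big)+e^{-R}, && \pd_rU=iR(U-a);
\tag{$P_b$}\label{Pb}\\
&c=1, && U=a.\tag{$P_c$}\label{Pc}
\end{align}
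In all cases $c\le2$ in $B_R$, $c\ge\frac12$ in $B_{R/2}$, and $c\to1$ locally
uniformly as $R\to\infty$.

\subsection{The pseudo-conformal bound}

Assume (a). The inequalities $p_S<p<p_E$ are equivalent to
\begin{equation}\label{range}
\frac n{p+1}<\si<\frac{np}{p+1},
\end{equation}
and $p<p_E$ also means $n(p-1)<2(p+1)$. It follows that $-1<s<1$ and
$\theta:=\si'(p+1)-n>0$. Decompose
\[
U=U_0+e^{i|y|^2/2}Z,\qquad U_0=\zeta(|y|)a,
\]
and put $Z_0=e^{-i|y|^2/2}U_0$ and $f=e^{-i|y|^2/2}\cL U_0$. Since $D_\si a=0$,
we have $|Z_0|\lec\bka y^{-\si}$ and $|f|\lec\bka y^{-\si-2}$. By
\eqref{gaugeZ}, problem \eqref{Pa} is the case $\la=1$ of
\begin{equation}\label{Zeq}
\Delta Z+iD_{\si'}Z=\la\big(N(Z+Z_0)-f\big)\ \text{ in }B_R,\qquad
D_{\si'}Z=0\ \text{ on }S_R .
\end{equation}

\begin{theorem}[A priori bound in case (a)]\label{thA}
If $Z$ solves \eqref{Zeq} with $\la\in[0,1]$, then
\begin{equation}\label{boundA}
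\int_{B_R}\big(|\nb Z|^2+\la|Z|^{p+1}\big)
+\int_{S_R}\Big(\frac{|Z|^2}R+\la R|Z|^{p+1}\Big)\lec\la .
\end{equation}
\end{theorem}

\begin{proof}
Let $h=N(Z+Z_0)-N(Z)-f$, so that
$|h|\lec\bka y^{-\si-2}+\bka y^{-\si}|Z|^{p-1}$. Multiply the equation by
$\overline{D_{\si'}Z}$ and take the real part. The term $iD_{\si'}Z$ drops out,
and \eqref{Poh} with $\kappa=\si'$ gives
\[
(s+1)\int_{B_R}|\nb Z|^2+\la\theta\int_{B_R}F(Z)
+\int_{S_R}\Big(\frac{\si'^2|Z|^2}{2R}+\la RF(Z)\Big)
\le\la\int_{B_R}|h|\,|D_{\si'}Z| .
\]
We have $\bka y^{-\si-1}\in L^2$ because $s<1$, and $\bka y^{-\si}\in L^{p+1}$ by
\eqref{range}. Since $p<3$, the exponent $q=\frac{2(p+1)}{3-p}$ is finite and
$(\si-1)q=\si(p+1)>n$, so $\bka y^{1-\si}\in L^q$. With
$X=\|Z\|_{L^{p+1}(B_R)}$, H\"older's inequality yields
\[
\|\bka yh\|_{L^2(B_R)}+\|h\|_{L^{(p+1)/p}(B_R)}\lec1+X^{p-1}.
\]
The right side of the previous inequality is therefore at most
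\[
C\la(1+X^{p-1})(\|\nb Z\|_{L^2}+X)
\le\frac{s+1}2\|\nb Z\|_{L^2}^2+C\la(1+X^{2p-2}+X^p).
\]
Both $2p-2$ and $p$ are less than $p+1$, so Young's inequality gives
\eqref{boundA}.
\end{proof}

\subsection{The mass bound}

Assume (b), so that $s>0$. Put $G=\|g\|^2_{L^2(\Sp)}$ and $m(r)=r^{-2s}M(r)$. The
point of the next theorem is that $m$ is almost nondecreasing, while the boundary
condition controls $m(R)$.

\begin{theorem}[A priori bound in case (b)]\label{thB}
There are constants $b_0\ge1$ and $C$, depending only on $n$ and $p$, such that
every solution of \eqref{Pb} satisfies
\begin{gather}
\int_{S_R}|U|^2\le4GR^{2s-1},\qquad m(r)\le CG\quad(b_0\le r\le R),\label{B1}\\
\int_{B_R\setminus B_{2b_0}}|y|^{-2s-2}\big(|\nb U|^2+c|U|^{p+1}\big)\le CG,
\label{B2}\\
\int_1^2\zeta'(\xi)\,m(b\xi)\,d\xi\le\frac G{2s}+\frac{CG}{b^2}
\qquad(b_0\le b\le R/2).\label{B3}
\end{gather}
\end{theorem}

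\begin{proof}
On $S_R$ we have $\Im(\bar U\pd_rU)=R(\rho-\Re\bar Ua)$. Hence \eqref{imag} at
$r=R$ reads
\begin{equation}\label{flux}
2sM(R)+R\int_{S_R}|U-a|^2=R\int_{S_R}|a|^2=GR^{2s}.
\end{equation}
This gives $m(R)\le G/(2s)$ and the first bound in \eqref{B1}. On $S_R$ we also
have $|\pd_r\rho|\le2R|U||a|$, so $\int_{S_R}|\pd_r\rho|\le4GR^{2s}$.

Let $e=|\nb U|^2+c|U|^{p+1}$. The right side of \eqref{imag} equals
$\frac12r^{2s+1}m'(r)$. Integrating \eqref{real} over $S_r$, we obtain
\[
m'(r)=r^{-2s-2}\int_{S_r}(2e-\Delta\rho).
\]
For $1\le b\le R/2$, multiply this by $\zeta(r/b)$ and integrate over $(0,R)$.
With $w=\zeta(|y|/b)|y|^{-2s-2}$, the result is
\[
\int_1^2\zeta'(\xi)m(b\xi)\,d\xi+2\int_{B_R}we
=m(R)+\int_{B_R}\rho\,\Delta w+\int_{S_R}(w\,\pd_r\rho-\rho\,\pd_rw).
\]
The last integral is at most $CGR^{-2}$. The function $\Delta w$ vanishes in
$B_b$ and is bounded by $C|y|^{-2s-4}$. Summing over dyadic annuli, we find
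\begin{equation}\label{almost}
\int_1^2\zeta'(\xi)m(b\xi)\,d\xi+2\int_{B_R}we
\le\frac G{2s}+\frac{CG}{R^2}+\frac C{b^4}\sup_{b\le r\le R}m(r).
\end{equation}

Since $M$ is nondecreasing, the first term on the left is at least
$2^{-2s}m(b)$, and $m(r)\le2^{2s}m(R)$ for $R/2\le r\le R$. Thus
$\mu=\sup_{b_0\le r\le R}m(r)$ satisfies $\mu\le CG+Cb_0^{-4}\mu$. Choosing $b_0$
large completes the proof of \eqref{B1}. Now \eqref{B2} and \eqref{B3} follow
from \eqref{almost}.
\end{proof}

\begin{theorem}[The nonlinear term in case (b)]\label{thN}
There are $\de>0$ and $r_1$, depending only on $n$ and $p$, such that every
solution of \eqref{Pb} satisfies
\begin{equation}\label{nonlin}
\int_{A_r\cap B_R}c|U|^p\lec r^{2s+\si-\de},\qquad r_1\le r\le R .
\end{equation}
\end{theorem}

\begin{proof}
Note that $2s+\si=n-\si$. If $p\le2$, then \eqref{B1} and H\"older's inequality
bound the integral by $Cr^{n-\si p}=Cr^{n-\si-2}$. If $p>2$, write
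\[
c|U|^p=(c|U|^2)^{\frac1{p-1}}(c|U|^{p+1})^{\frac{p-2}{p-1}}.
\]
By \eqref{B1} and \eqref{B2}, for every measurable $Y\subset A_r\cap B_R$,
\begin{equation}\label{crude}
\int_Yc|U|^p\lec\big(\sup_Yc\big)^{\frac1{p-1}}\,r^{2s+2-\si}.
\end{equation}
For $p<3$ we have $\si>1$, and \eqref{nonlin} follows with $\de=2\si-2$.

It remains to treat $3\le p<p_*$. In this case
\[
\gamma:=\Big(1+\frac2n\Big)\frac2{p-2}-\frac83>0 .
\]
Put $\e=\frac18\min\{\gamma,1\}$, $\tau=r^{-\e}$ and $\ell=r^{-1/3}$. We take
$r_1$ so large that $r\ge4b_0$, $\tau\le\frac12$ and $\ell\le\tau r/8$.

\emph{Step 1. The boundary layer.} Where $|y|\ge(1-\tau)R$ we have
$c\le e^{-1/(8\tau)}+e^{-r}$. By \eqref{crude}, this part of $A_r\cap B_R$
contributes less than any power of $r$. So we only need to consider
$X=A_r\cap B_{(1-\tau)R}$. Let
\[
X^*=\big\{r/2<|y|<4r,\ |y|<(1-\tau/4)R\big\}.
\]
This set contains the $(\tau r/2)$-neighbourhood of $X$, and in it
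$|\nb c|\lec\tau^{-2}r^{-1}c$. Since $|\nb Q|\le|\nb U|+|y||U|$, Theorem
\ref{thB} gives, in the notation of Lemma \ref{Euler},
\begin{equation}\label{three}
\int_{X^*}\rho\lec r^{2s},\qquad\int_{X^*}|T|\lec r^{2s+2},\qquad
\int_{X^*}|\mathbf f|\lec\tau^{-2}r^{2s+1}.
\end{equation}

\emph{Step 2. The pressure.} Let $\eta_\ell\ge0$ be a standard mollifier
supported in $B_\ell$. Let $\chi\ge0$ be a smooth function which equals $1$ on
the $\ell$-neighbourhood of $X$, is supported in its $(\tau r/4)$-neighbourhood,
and satisfies $\chi\le1$ and $|\nb\chi|\lec(\tau r)^{-1}$. Put
$\mathsf A=\chi\,(T*\eta_\ell)$. By \eqref{mom} and \eqref{three},
\[
\|\div\mathsf A\|_{L^1}\lec
\tau^{-1}r^{2s+1}+\ell^{-3}r^{2s}+\tau^{-2}r^{2s+1}\lec r^{2s+1+2\e}.
\]
The middle term comes from the dispersive term, and it dictated the choice of
$\ell$. Since $\mathsf A\ge\chi\,(P*\eta_\ell)I$, Theorem \ref{SerreT} yields
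\begin{equation}\label{press}
\|\chi\,(P*\eta_\ell)\|_{L^{n/(n-1)}}\lec r^{2s+1+2\e}.
\end{equation}

\emph{Step 3. The set of large amplitude.} For $\Lambda>0$ let
$\Sigma=\{y\in X:|U(y)|>\Lambda\}$, and let $\Sigma_\ell$ be its
$\ell$-neighbourhood. Choose a maximal $2\ell$-separated subset $\{y_j\}$ of
$\Sigma$. The balls $B(y_j,\ell)$ are disjoint and lie in $X^*$. By
\eqref{mean}, each of them satisfies
$\int_{B(y_j,\ell)}\rho\gtrsim\Lambda^2r^{-n}$. So there are at most
$C\Lambda^{-2}r^{2s+n}$ of them. The balls $B(y_j,3\ell)$ cover $\Sigma_\ell$,
whence
\[
|\Sigma_\ell|\lec\Lambda^{-2}r^{2s+2n/3}.
\]
By \eqref{press}, H\"older's inequality and $2s/n=1-2\si/n$,
\[
\int_\Sigma P\le\int_{\Sigma_\ell}P*\eta_\ell
\lec|\Sigma_\ell|^{1/n}r^{2s+1+2\e}
\lec\Lambda^{-2/n}\,r^{2s+\frac83-\frac{2\si}n+2\e}.
\]
On $\Sigma$ we have $c|U|^p\lec P/\Lambda$, and on $X\setminus\Sigma$ we have
$c|U|^p\le2\Lambda^{p-2}\rho$. Therefore
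\[
\int_Xc|U|^p\lec r^{2s}\Big(\Lambda^{p-2}
+\Lambda^{-1-\frac2n}\,r^{\frac83-\frac{2\si}n+2\e}\Big).
\]
Take $\Lambda=r^{\frac\si{p-2}-\e}$. Because $\si+\frac\si{p-2}=\frac2{p-2}$,
the bracket is at most $r^{\si-\e}+r^{\si-\gamma+4\e}$. This proves
\eqref{nonlin} with $\de=\e$.
\end{proof}

\subsection{The energy bound}

Assume (c), so that $s>1$. Define
\[
\cE(v,r)=\int_{B_r}\big(|\nb v|^2+2F(v)\big),\qquad
\cH(v,r)=r^{2-2s}\cE(v,r)+\si r^{1-2s}\int_{S_r}|v|^2 .
\]
The number $\cH(a,r)$ is finite and independent of $r$. The quantity $\cH$ is the
one in the monotonicity formula for supercritical elliptic equations
\cite{Pacard}. It remains monotone for \eqref{prof}, because the additional term
in $\cL$ is $-i$ times the multiplier.

\begin{theorem}[A priori bound in case (c)]\label{thC}
Every solution of \eqref{Pc} satisfies
\begin{equation}\label{boundC}
\cH(U,r)\le\cH(a,1)\quad(0<r\le R),\qquad
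\int_{S_R}|D_\si U|^2\lec R^{2s-1}.
\end{equation}
\end{theorem}

\begin{proof}
We have $\Delta U-N(U)=iD_\si U$, so the left side of \eqref{Poh} vanishes for
$\kappa=\si$ and $\la=1$. Since $n-\si(p+1)=2(s-1)$, we obtain
\begin{equation}\label{PohC}
2(s-1)\cE(U,r)+\frac1r\int_{S_r}|D_\si U|^2
=r\int_{S_r}\Big(|\nb_TU|^2+\frac{\si^2}{r^2}|U|^2+2F(U)\Big).
\end{equation}
At $r=R$ we may replace $U$ by $a$ on the right. By homogeneity, the right side
then equals
\[
R\,\pd_R\cE(a,R)=2(s-1)\cE(a,R)=2(s-1)R^{2s-2}\cE(a,1).
\]
This proves the second bound, and also $\cH(U,R)\le\cH(a,R)$. Next,
\[
\pd_r\cH(U,r)=r^{1-2s}\Big[(2-2s)\cE(U,r)
+\int_{S_r}\Big(r|\nb U|^2+2rF(U)+2\si\Re\bar U\pd_rU
+\frac{2\si^2}r|U|^2\Big)\Big].
\]
Substituting \eqref{PohC} gives
$\pd_r\cH(U,r)=2r^{-2s}\int_{S_r}|D_\si U|^2\ge0$.
\end{proof}

\section{Existence for the profile equation in balls}\label{S4}

We use the Leray-Schauder theorem in the form \cite[Theorem 11.3]{GT}. A
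continuous compact map $\mathcal S$ of a Banach space into itself has a fixed
point if the solutions of $v=\la\mathcal Sv$, $0\le\la\le1$, form a bounded set.
In this section $R$ and $g$ are fixed, and constants may depend on them.

\begin{theorem}[Existence in balls]\label{exist}
In the corresponding ranges of $p$, each of the problems \eqref{Pa}, \eqref{Pb},
\eqref{Pc} has a solution $U\in C^2(\bar B_R)$.
\end{theorem}

\begin{proof}
\emph{Problem \eqref{Pa}.} The operator $\Delta+iD_{\si'}$ with the Robin
condition in \eqref{Zeq} is Fredholm of index zero from $H^1(B_R)$ to its dual.
It is injective by Theorem \ref{thA} with $\la=0$. Let $\mathcal SZ$ be the
solution of the linear problem with right side $N(Z+Z_0)-f$. Since $p<p_E$, the
embedding $H^1(B_R)\subset L^{p+1}(B_R)$ is compact. Hence $\mathcal S$ is
continuous and compact on $H^1(B_R)$.

A solution of $Z=\la\mathcal SZ$ solves \eqref{Zeq}, and it belongs to
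$C^2(\bar B_R)$ by the usual subcritical bootstrap. By Theorem \ref{thA} these
solutions are bounded in $H^1(B_R)$. So $\mathcal S$ has a fixed point.

\emph{Problems \eqref{Pb} and \eqref{Pc}.} For real $W\in L^\infty(B_R)$,
consider the linear equation $\cL U=WU$ with the given boundary condition. If $a$
is replaced by $0$, then $U=0$. This follows from $s>0$ and \eqref{flux} in the
first case, and from \eqref{imag} in the second. By the Fredholm alternative the
linear problem has a unique solution. Fix $q>n$. For $\|W\|_{L^\infty}\le K$,
elliptic regularity gives $\|U\|_{W^{2,q}}\le C_K(1+\|U\|_{L^2})$.

We claim that $\|U\|_{L^2}\le C_K$. Otherwise there are potentials $W_j$ with
$\|W_j\|_{L^\infty}\le K$ whose solutions satisfy $J_j=\|U_j\|_{L^2}\to\infty$.
Along a subsequence, $W_j$ converges weakly-$*$ to a real $W$, and $U_j/J_j$
converges in $C^1(\bar B_R)$. The limit is a nonzero solution of the homogeneous
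problem with potential $W$, which is impossible.

For $v\in C(\bar B_R)$, let $\mathcal Sv$ be the solution with $W=c|v|^{p-1}$. By
the claim, $\mathcal S$ is compact on $C(\bar B_R)$. By uniqueness for the linear
problem it is continuous. If $v=\la\mathcal Sv$, then $v$ solves \eqref{profc}
with $a$ replaced by $\la a$ in the boundary condition, and $v\in C^2(\bar B_R)$
by the Schauder estimates.

To bound $v$, put $K_0=1+\max_{S_R}|a|$. Let $y_0$ be a maximum point of
$|v|-\frac12K_0|y|^2$ in $\bar B_R$. It suffices to bound $|v(y_0)|$, so we may
assume $v(y_0)\ne0$. If $y_0\in B_R$, then $\Delta|v|(y_0)\le nK_0$, and
\eqref{Kato} gives
\[
e^{-R}|v(y_0)|^p\le\tfrac14R^2|v(y_0)|+nK_0 .
\]
This bounds $|v(y_0)|$. If $y_0\in S_R$, then $|v(y_0)|\le K_0$ for \eqref{Pc}.
For \eqref{Pb} this case cannot occur, because the boundary condition gives
$\pd_r|v|\le R|a|<K_0R$ at $y_0$. Hence $\mathcal S$ has a fixed point.
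\end{proof}

\section{The data at infinity}\label{S5}

We first put the bounds of Section \ref{S3} in a common form.

\begin{lemma}\label{common}
There are $r_1$ and $0<\de<\min\{2,n-\si\}$, depending only on $n$ and $p$, such
that every solution of \eqref{Pa}, \eqref{Pb} or \eqref{Pc} satisfies
\begin{gather}
\int_{A_r\cap B_R}\big(r^{-2}|U|+c|U|^p\big)\lec r^{n-\si-\de},
\qquad r_1\le r\le R,\label{C1}\\
\int_{S_R}\big(R^{-1}|U|+|\pd_rU-iR(U-a)|\big)\lec R^{n-\si-\de}.\label{C2}
\end{gather}
\end{lemma}

\begin{proof}
In case (a), Theorem \ref{thA} gives $\|U\|_{L^{p+1}(B_R)}\lec1$ and
$\int_{S_R}|U-a|\lec R^{\frac{np}{p+1}-1}$. On $S_R$ the boundary condition gives
\[
\pd_rU-iR(U-a)=-R^{-1}\big(\si a+\si'(U-a)\big).
\]
Now use H\"older's inequality together with
$\frac{np}{p+1}-2<\frac n{p+1}<n-\si$.

In case (b), use \eqref{B1}, \eqref{nonlin} and the Cauchy-Schwarz inequality.
The second term in \eqref{C2} vanishes.

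In case (c), Theorem \ref{thC} gives
$\int_{B_r}|U|^{p+1}\lec r^{n-\si(p+1)}$ and
$\int_{S_R}|\pd_rU|^2\lec R^{2s-3}$. Since $U=a$ on $S_R$, H\"older's inequality
gives both bounds, even with $\de=2$.
\end{proof}

\begin{lemma}\label{transmit}
Let $\varphi(x)=|x|^{1+\si-n}\eta(|x|)\,Y(x/|x|)$, where $Y\in C^\infty(\Sp)$ and
$\eta\in C_c^\infty((r_-,r_+))$ with $0<r_-<r_+$. If $br_-\ge r_1$ and
$br_+\le R$, then every solution of \eqref{Pa}, \eqref{Pb} or \eqref{Pc}
satisfies
\begin{equation}\label{trans}
\Big|\int_{\R^n}b^\si U(bx)\,\varphi(x)\,dx-\int_{\R^n}a\varphi\Big|
\lec C_\varphi\,b^{-\de}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_\infty=\int_0^\infty\eta$, and put
\[
\psi(y)=|y|^{\si-n}Y(y/|y|),\qquad \psi_b(y)=\psi(y)\int_0^{|y|/b}\eta .
\]
Then $\psi_b$ vanishes in $B_{br_-}$ and equals $\eta_\infty\psi$ near $S_R$.
Moreover,
\[
\div(y\psi_b)=\si\psi_b+b^{\si-n}\varphi(y/b),\qquad
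\eta_\infty R\int_{S_R}a\psi=\eta_\infty\int_{\Sp}gY=\int_{\R^n}a\varphi .
\]
Multiply \eqref{profc} by $\psi_b$ and integrate by parts over $B_R$. This gives
\[
\begin{split}
i\Big(\int b^\si U(bx)\varphi(x)\,dx-\int a\varphi\Big)
&=\int_{B_R}\big(cN(U)\psi_b-U\Delta\psi_b\big)\\
&\quad+\eta_\infty\int_{S_R}
\Big(U\pd_r\psi-\big(\pd_rU-iR(U-a)\big)\psi\Big).
\end{split}
\]
We have $|\psi_b|+|y|^2|\Delta\psi_b|\le C_\varphi|y|^{\si-n}$. By \eqref{C1},
the annulus $A_r$ contributes $O(r^{-\de})$ to the volume integral. The sum over
$r=2^jbr_-$, $j\ge0$, is $O(b^{-\de})$. By \eqref{C2} the surface integral is
$O(R^{-\de})$, and $R\ge br_+$.
\end{proof}

\section{Self-similar solutions}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
Choose smooth functions $g_k$ converging to $g$ in the norm named in (a), (b) or
(c). Let $U_k$ be the solution given by Theorem \ref{exist} for $R=k$ and the
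datum $g_k$. By \eqref{KO} the $U_k$ are locally uniformly bounded. By interior
elliptic estimates, a subsequence converges in $C^1_\loc(\R^n)$ to a solution $U$
of \eqref{prof}. The Schauder estimates give $U\in C^2$, and $U\in C^\infty$ when
$N$ is a polynomial. Thus \eqref{SS} defines a classical solution for $t>0$. We
write it as
\[
u(x,t)=b^\si U(bx),\qquad b=(2t)^{-1/2}.
\]

The bounds \eqref{C1}, with $c=1$, and \eqref{trans} pass to the limit. Summing
\eqref{C1} over dyadic annuli and using $\si p=\si+2$, we obtain
\[
\int_{B_1}\big(|u(x,t)|+|u(x,t)|^p\big)\,dx\lec b^{2-\de}
\lec t^{-1+\de/2},\qquad 0<t\le\tfrac12 .
\]
By self-similarity, $u$ and $|u|^p$ are integrable on every bounded subset of
$\R^n\times[0,\infty)$. For $\varphi\in C_c^\infty(\R^n)$,
\begin{equation}\label{ddt}
\frac d{dt}\int u\varphi=i\int\big(u\Delta\varphi-N(u)\varphi\big),
\end{equation}
and the right side is integrable near $t=0$. Hence $u(t)$ converges in
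$\mathcal D'(\R^n)$ to a distribution $a_*$, which is homogeneous of degree
$-\si$.

By \eqref{trans}, $a_*$ and $a$ agree on the test functions of Lemma
\ref{transmit}. These span a dense subspace of
$C_c^\infty(\R^n\setminus\{0\})$. So $a_*-a$ is supported at the origin. It is
homogeneous of degree $-\si>-n$, and therefore it is zero.

In case (a), the norms $\|U_k\|_{L^{p+1}(B_k)}$ are bounded, so
$U\in L^{p+1}(\R^n)$.

In case (b), the second bound in \eqref{B1} holds for $U$ and all $r\ge b_0$. For
$r\le b_0$, \eqref{KO} gives $m(r)\le C$. Since
$\int_{B_r}|u(t)|^2=r^{2s}m(br)$, this proves \eqref{Morrey}. In particular
$u(t)\rightharpoonup a$ in $L^2(B_2)$. Let
\[
\omega(x)=\int_{|x|}^\infty\zeta'(\xi)\,\xi^{-2s}\,d\xi .
\]
This weight is nonnegative, vanishes outside $B_2$, and is a positive constant on
$B_1$. We have $\int|a|^2\omega=G/(2s)$, so \eqref{B3} says that
\[
\int|u(t)|^2\omega\le\int|a|^2\omega+CGt .
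\]
Together with weak convergence, this gives $\int|u(t)-a|^2\omega\to0$. Thus
$u(t)\to a$ in $L^2(B_1)$, and on every ball by scaling.

In case (c), \eqref{boundC} gives $\cH(u(t),1)=\cH(U,b)\le\cH(a,1)$. Hence
$u(t)\rightharpoonup a$ in $H^1(B_1)$ and in $L^{p+1}(B_1)$. Each of the three
terms of $\cH(\cdot,1)$ is weakly lower semicontinuous, so each converges to its
value at $a$. By uniform convexity, $u(t)\to a$ strongly in both spaces. Scaling
extends this to every ball.
\end{proof}

{\it Remark.} In case (a) we have
$\|u(t)\|_{L^{p+1}}=(2t)^{-\beta}\|U\|_{L^{p+1}}$, which is \eqref{CW}, and
$0<\beta p<1$ by \eqref{range}. Thus \eqref{ddt} holds for Schwartz functions
$\varphi$, with a right side integrable near $t=0$, and $u(t)\to a$ in
$\mathcal S'(\R^n)$. Using $e^{i(t-t')\Delta}\varphi$ as the test function at
time $t'$, we get the integral equation
\[
u(t)=e^{it\Delta}a-i\int_0^te^{i(t-t')\Delta}N(u(t'))\,dt'
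\qquad\text{in }\mathcal S'(\R^n).
\]

In all three cases the profile obeys the pointwise bound \eqref{KO}, with a
constant independent of $g$. Its behaviour at infinity is controlled here only in
integral norms, and we do not obtain pointwise decay.

\end{document}
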